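\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title[Boundary regularity for the harmonic map flow]{Boundary flux and the absence of boundary singularities for the harmonic map flow from surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For the harmonic map flow from a compact surface into an arbitrary closed manifold, with smooth Dirichlet data that may depend on time, we prove that no singularity forms on the boundary in finite time. In particular, all singular points of the Struwe--Chang solution are interior. The proof rests on a linear estimate for a single map. The energy surrounding the bubbles of height at most \(d\) is bounded by the squared inward slope beneath them and the squared norm of the tension field, with one factor \(\log(1/d)\). The same slope enters the evolution of a first moment of the energy with a repulsive sign. Lowering the highest bubble from height \(d\) by a fixed factor therefore costs \(c/\log(1/d)\) in time and dissipation, and these costs are not summable.
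\end{abstract}
\maketitle

\section{\bf Introduction}

Let \((M,g)\) be a smooth compact surface with nonempty boundary, and let \(N\subset\mathbb R^n\) be a closed submanifold. Write \(\Pi(p)\) for the orthogonal projection onto \(T_pN\). For \(T<\infty\) and \(\gamma\in C^\infty(\partial M\times[0,T];N)\), consider a solution \(u\in C^\infty(M\times[0,T);N)\) of
\begin{equation}\label{eq:flow}
\left\{
\begin{aligned}
 &u_t=\Pi(u)\Delta_g u &&\text{in }M\times[0,T),\\
 &u=\gamma &&\text{on }\partial M\times[0,T).
\end{aligned}
\right.
\end{equation}
A point \(P\in M\) is \emph{singular} if \(|\nabla u|\) is unbounded on \(U\times[0,T)\) for every neighborhood \(U\) of \(P\). The question is whether a singular point can lie on \(\partial M\).

Hamilton \cite{Hamilton} solved the Dirichlet problem for targets of nonpositive curvature. For general targets, Struwe \cite{Struwe} constructed a global weak solution on closed surfaces with finitely many singular points, and Chang \cite{Chang} extended the theory to surfaces with boundary. Interior singularities occur \cite{ChangDingYe}, even at prescribed points \cite{DavilaDelPinoWei}. Chang's theory leaves open whether they occur on the boundary. By Lemaire's theorem \cite{Lemaire} no bubble is a half-plane, but a sphere could still approach \(\partial M\) while shrinking faster than its distance to it. Jost, Liu and Zhu \cite{JostLiuZhu} prove the energy identity in this situation. Boundary singularities are excluded for equivariant maps of the disc, see \cite[Proposition~A.13]{Samuelian}. We know of no earlier result that excludes them in general. They do occur for the harmonic map flow with a free boundary \cite{SireWeiZheng}, and for a semilinear heat equation with a Dirichlet condition \cite[Theorem~1]{DelPinoMussoWei}.

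In Theorem~\ref{thm:main} we prove that every singular point of \eqref{eq:flow} is interior. Thus \(u\) extends smoothly to time \(T\) in a neighborhood of \(\partial M\). No symmetry, smallness or convexity is assumed, and the target need not be analytic. Corollary~\ref{cor:global} gives the consequence for the global weak solution. Concentration as \(t\to\infty\) is not covered.

The starting point is the work of Long, Tao and Zou on \(\Delta v=\lambda v^{-p}\). They keep the boundary term of a domain-variation identity centered at height \(h\), where it is a positive multiple of \(h\int v_y^2\), and use its sign to rule out interior degeneracy of half-plane limits \cite[Section~3.2]{LongTaoZou}. They then describe the solution at a moving point through the inward slope beneath it \cite[Theorem~3.1]{LongTaoZou}. We carry both steps over to \eqref{eq:flow}. A classification of limits does not suffice here, because the repulsion of a small bubble disappears in the limit. Its place is taken by Theorem~\ref{thm:slope}, which bounds the energy around the bubbles linearly by the boundary flux, however small that flux is. The flux then absorbs the cutoff errors in the evolution of a height moment, see Proposition~\ref{prop:moment}.

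The weighted inequality in Section~\ref{sec:weighted} is of the type introduced by Carleman \cite{Carleman} and H\"ormander \cite{Hormander}. Its weight contains the logarithmic potential of the energy density, which makes it a quantitative form of the unique continuation step in \cite{Lemaire}. The \(L^{4/3}\) absorption in Lemma~\ref{lem:L4} goes back to Sacks and Uhlenbeck \cite{SacksUhlenbeck}. Neck estimates are combined with the stress tensor to control a concentration scale in Waldron's work on the Yang--Mills flow \cite{Waldron}.

\section{\bf Collar coordinates, boundary flux, and the singular set}

\subsection{Two identities in a conformal collar}

Each component of \(\partial M\) has a collar
\[
 \Sigma=\T\times[0,2],\qquad \T=\mathbb R/L\mathbb Z,\qquad
 g=\sigma^2(\mathrm dx^2+\mathrm dy^2),
\]
with \(\sigma\) smooth and positive and with the component given by \(y=0\). Indeed, take for \(y\) a positive harmonic function that vanishes on the component, apply Hopf's lemma, and take for \(x\) its conjugate. We may pass to a thinner collar and rescale, so we assume \(L\ge10\). Put \(\Sigma_h=\T\times(0,h)\). In the collar, gradients, discs and integrals are Euclidean, discs are intersected with \(\Sigma\), and integrals over \(\T\) are taken at \(y=0\). Set
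\[
 \tau=\Pi(u)\Delta u,\qquad q=1+\|\tau\|_{L^2(\Sigma)} .
\]
The flow reads \(u_t=\sigma^{-2}\tau\). Fix a smooth nonincreasing function \(\beta\) with \(\beta=1\) on \((-\infty,2]\) and \(\beta=0\) on \([3,\infty)\).

\begin{lemma}\label{lem:identities}
Let \(\psi\in C^1(\Sigma)\) and \(\varphi\in C^1(\Sigma\times[0,T))\) vanish near \(y=2\). Then
\begin{align}
 -\int\psi\,u_y\cdot\tau
 &=\frac12\int_\T\psi\bigl(|u_y|^2-|\gamma_x|^2\bigr)
  +\int\Bigl(\psi_x\,u_x\cdot u_y+\frac{\psi_y}2\bigl(|u_y|^2-|u_x|^2\bigr)\Bigr),
 \label{eq:flux-identity}\\
 \frac12\frac{\mathrm d}{\mathrm dt}\int\varphi|\nabla u|^2
 &=\frac12\int\varphi_t|\nabla u|^2
  -\int\sigma^{-2}\bigl(\varphi\tau+\nabla\varphi\cdot\nabla u\bigr)\cdot\tau
  -\int_\T\varphi\,u_y\cdot\gamma_t .
 \label{eq:energy-identity}
\end{align}
The first identity holds for every smooth map with boundary values \(\gamma\).
\end{lemma}

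\begin{proof}
Since \(u_y\) is tangent to \(N\),
\[
 u_y\cdot\tau=u_y\cdot\Delta u
 =\partial_x(u_x\cdot u_y)+\tfrac12\partial_y\bigl(|u_y|^2-|u_x|^2\bigr).
\]
Multiply by \(\psi\) and integrate by parts. For \eqref{eq:energy-identity}, integrate \(\varphi\nabla u\cdot\nabla u_t\) by parts and use \(u_t\cdot\Delta u=\sigma^{-2}|\tau|^2\).
\end{proof}

With \(\psi=\beta(2y)\), identity \eqref{eq:flux-identity} gives
\begin{equation}\label{eq:total-flux}
 \int_\T|u_y|^2\le C\bigl(1+\|\nabla u\|_{L^2(\Sigma)}^2
 +\|\nabla u\|_{L^2(\Sigma)}\|\tau\|_{L^2(\Sigma)}\bigr).
\end{equation}

\subsection{Energy concentration at a finite time}

The next lemma is due to Struwe \cite{Struwe} and Chang \cite{Chang} when \(\gamma\) does not depend on time. We include the usual proof to cover general data.

\begin{lemma}\label{lem:singular-set}
The energy \(E(t)=\frac12\int_M|\nabla u|^2\) is bounded on \([0,T)\), and \(u_t\in L^2(M\times(0,T))\). The measures \(|\nabla u(t)|^2\dd v_g\) converge weakly to a finite measure \(\mathfrak m\) as \(t\uparrow T\). The singular set \(S\) is finite, each of its points is an atom of \(\mathfrak m\), and \(u\) extends smoothly to \((M\setminus S)\times[0,T]\).
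\end{lemma}

\begin{proof}
Let \(\nu\) be the outer normal. By \eqref{eq:total-flux} on each boundary component and Young's inequality,
\[
 E'=-\|u_t\|_2^2+\int_{\partial M}u_\nu\cdot\gamma_t
 \le-\tfrac12\|u_t\|_2^2+C(1+E).
\]
Gronwall's lemma gives the first two assertions. For \(\varphi\in C^1(M)\), the computation behind \eqref{eq:energy-identity} bounds the time derivative of \(\int_M\varphi|\nabla u|^2\) by \(C_\varphi(1+\|u_t\|_2^2)\). This is integrable, so \(\mathfrak m\) exists.

Let \(P\in S\) and let \(\rho>0\) be small. Choose \((z_k,t_k)\) to maximize \((\rho-\dist(z,P))|\nabla u(z,t)|\) on \(\overline B_\rho(P)\times[0,T-1/k]\). The maxima diverge. Hence \(t_k\to T\), and \(\lambda_k=|\nabla u(z_k,t_k)|^{-1}\) is \(o(\rho-\dist(z_k,P))\). For large \(k\) it follows that \(|\nabla u|\le2/\lambda_k\) on \(B_{\lambda_k}(z_k)\times[t_k-\lambda_k^2,t_k]\). After parabolic rescaling, \(u\) solves a heat equation with bounded right side and with boundary data bounded in \(C^2\). Interior and boundary \(L^p\) estimates give a uniform H\"older bound for its gradient near the center. Thus \(u(t_k)\) has energy at least \(\eps_*\) in \(B_{\lambda_k}(z_k)\), with \(\eps_*>0\) independent of \(P\) and \(\rho\). Letting \(k\to\infty\) and then \(\rho\to0\) gives \(\mathfrak m(\{P\})\ge\eps_*\). So \(S\) is finite. Off \(S\) the gradient is locally bounded, and linear parabolic theory gives the smooth extension.
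\end{proof}

From now on \(\Lambda\) is a bound for \(\int_\Sigma|\nabla u|^2\). Constants \(C,c>0\) may depend on \(N\), \(\Lambda\), \(L\), \(\sigma\) and the \(C^2\) norm of \(\gamma\). Lemma~\ref{lem:singular-set} and \eqref{eq:total-flux} give
\begin{equation}\label{eq:q}
 \int_0^Tq^2\dd t<\infty,\qquad \int_\T|u_y|^2\le Cq .
\end{equation}
If \(\varphi\) in \eqref{eq:energy-identity} is independent of \(t\) and \(|\varphi|\le C\), it follows that
\begin{equation}\label{eq:local-variation}
 \Bigl|\frac{\mathrm d}{\mathrm dt}\int\varphi|\nabla u|^2\Bigr|
 \le Cq^2+Cq\Bigl(\int|\nabla\varphi|^2|\nabla u|^2\Bigr)^{1/2}.
\end{equation}

\section{\bf Inward slopes and the energy around the bubbles}

Time plays no role in this section. The map \(u:\Sigma\to N\) is smooth, has boundary values \(\gamma\) at \(y=0\), and satisfies \(\int_\Sigma|\nabla u|^2\le\Lambda\). The second bound in \eqref{eq:q} still holds.

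\subsection{The slope estimate}

Let \(\eps_0>0\) be the constant of Lemma~\ref{lem:L4} below. It depends only on \(N\). For \(d>0\), the following condition says that there is no bubble above height \(d\):
\begin{equation}\tag{\(\mathrm H_d\)}
 \int_{B_{y/2}(x,y)}|\nabla u|^2\le\eps_0
 \qquad\text{for all }x\in\T,\ d\le y\le1 .
\end{equation}
The horizontal position of the bubbles is recorded by a weight. Extend \(u\) periodically in \(x\), and for \(0<h\le1/2\) put
\[
 m_h(x)=\int_0^2\!\int_{\mathbb R}\sech\Bigl(\frac{x-x'}h\Bigr)
 \beta(y/h)^2\,|\nabla u(x',y)|^2\dd x'\dd y .
\]
This function is nondecreasing in \(h\). It is positive everywhere unless it vanishes identically, and
\begin{equation}\label{eq:weight}
 m_h\le C,\qquad \int_\T m_h\le Ch,\qquad
 |m_h'|\le m_h/h,\qquad |m_h''|\le m_h/h^2 .
\end{equation}
The region in which we shall place cutoffs is
\[
 \Gamma_\ell=\bigl\{(x,y)\in\Sigma_{3\ell}:\ m_\ell(x)<\eps_0/4\ \text{ or }\ y>2\ell\bigr\}.
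\]

\begin{theorem}\label{thm:slope}
Assume \((\mathrm H_d)\) and \(2d\le\ell\le1/20\). Then
\begin{equation}\label{eq:slope}
 \frac1\ell\int_{\Gamma_\ell}m_\ell|\nabla u|^2
 \le C\Bigl(\frac d\ell\Bigr)^{1/3}\int_\T m_\ell|u_y|^2+C\ell\,q^2\log\frac1d ,
\end{equation}
with \(C\) independent of \(d\) and \(\ell\).
\end{theorem}

Nothing is assumed about the number, scales or relative positions of the bubbles below height \(d\), beyond the energy bound.

\subsection{A Cauchy--Riemann system}

Let \(\D_x=\Pi(u)\partial_x\) and \(\D_y=\Pi(u)\partial_y\) act on sections of \(u^*TN\otimes\mathbb C\), viewed as \(\mathbb C^n\)-valued functions. Put \(R=[\D_x,\D_y]\). There is \(C_N\), depending only on \(N\), such that every section \(v\) satisfies
\begin{equation}\label{eq:connection}
 |(\partial_x+i\partial_y)v-(\D_x+i\D_y)v|\le C_N|\nabla u||v|,\qquad
 |Rv|\le C_N|\nabla u|^2|v| .
\end{equation}
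Define
\[
 s=u_x-iu_y-\Pi(u)\gamma_x(x),\qquad f=(\D_x+i\D_y)s .
\]
Since \(\D_xu_y=\D_yu_x\), we have \((\D_x+i\D_y)(u_x-iu_y)=\tau\). The derivatives of \(\Pi(u)\gamma_x\) are bounded by \(C(1+|\nabla u|)\). Therefore
\begin{equation}\label{eq:s}
 \bigl||s|-|\nabla u|\bigr|\le C,\qquad \|f\|_{L^2(\Sigma)}\le Cq,\qquad
 s=-iu_y\quad\text{on }y=0 .
\end{equation}
Write \(\mathcal Ig(z)=\int|z-z'|^{-1}g(z')\dd z'\) for the Riesz potential in the plane. By the Hardy--Littlewood--Sobolev inequality it maps \(L^{4/3}\) to \(L^4\) and \(L^{6/5}\) to \(L^3\).

\begin{lemma}\label{lem:L4}
Let \(0\le\psi\le1\) be a Lipschitz function on \(\Sigma\), supported in a disc of radius \(\rho\le1/2\) with center in \(\{y\le1\}\). Lifting this disc to the half-plane, one has
\begin{equation}\label{eq:cauchy}
 \psi|s|\le\mathcal I\bigl(|\nabla\psi||s|+\psi|f|+C_N\psi|\nabla u||s|\bigr).
\end{equation}
There is \(\eps_0=\eps_0(N)>0\) such that \(\int_{\{\psi>0\}}|\nabla u|^2\le\eps_0\) implies
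\begin{equation}\label{eq:L4}
 \|\psi s\|_4\le C\bigl\||\nabla\psi|\,s\bigr\|_{4/3}+C\rho^{1/2}q .
\end{equation}
\end{lemma}

\begin{proof}
The function \(\xi=\psi s\) is purely imaginary on \(y=0\). Hence \(\xi(\bar z)=-\overline{\xi(z)}\) extends it to a compactly supported Lipschitz function on the plane, and \(|\bar\partial\xi|\) is even in \(y\). Apply the Cauchy--Pompeiu formula and \eqref{eq:connection}. For \(z,z'\) in the upper half-plane, \(|z-\overline{z'}|\ge|z-z'|\), and \eqref{eq:cauchy} follows. By H\"older's inequality,
\[
 \|\psi f\|_{4/3}\le C\rho^{1/2}q,\qquad
 \bigl\|\psi|\nabla u||s|\bigr\|_{4/3}\le\eps_0^{1/2}\|\psi s\|_4 .
\]
Take \(L^4\) norms in \eqref{eq:cauchy} and absorb the last term.
\end{proof}

For \(h\le1/5\) define the set of points that are regular at scale \(h\):
\[
 G_h=\Bigl\{z\in\Sigma_{3h}:\ \int_{B_{h/2}(z)}|\nabla u|^2\le\eps_0\Bigr\}.
\]
A standard cutoff in \eqref{eq:L4} gives
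\begin{equation}\label{eq:regular-point}
 \|\nabla u\|_{L^4(B_{h/4}(z))}^2\le C/h\qquad(z\in G_h,\ hq\le1).
\end{equation}

\subsection{A weighted inequality across the bubbles}\label{sec:weighted}

The following estimate carries information from the boundary to all regular points. It needs no smallness of the energy in between.

\begin{lemma}\label{lem:carleman}
Let \(hq\le1/10\), and let \(w\in C^2(\T)\) be positive with \(|w'|\le w/h\) and \(|w''|\le w/h^2\). For each \(\eta>0\) there is \(C_\eta\) such that
\begin{equation}\label{eq:carleman}
 \int_{G_h}w|s|^2\le\eta\int_{\{4h<y<5h\}}w|s|^2
 +C_\eta\Bigl(h\int_\T w|u_y|^2+h^2q^2\max w\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let \(\Phi\in C^2(\overline{\Sigma_{5h}})\) be real. Put \(\vartheta=\beta(y/h-2)\), \(\xi=e^\Phi\vartheta s\), and
\[
 \mathsf X=\D_x-i\Phi_y,\qquad \mathsf Y=\D_y+i\Phi_x .
\]
These derivatives are compatible with the real part \((\cdot,\cdot)\) of the Hermitian product. They satisfy
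\[
 (\mathsf X+i\mathsf Y)\xi=e^\Phi(\vartheta f+i\vartheta's),\qquad
 [\mathsf X,\mathsf Y]=R+i\Delta\Phi .
\]
As multiplication by \(i\) is skew, the product rule gives
\[
 2(\mathsf X\xi,i\mathsf Y\xi)
 =\partial_x(\xi,i\mathsf Y\xi)-\partial_y(\xi,i\mathsf X\xi)
 +\Delta\Phi\,|\xi|^2-(\xi,iR\xi).
\]
The left side is at most \(|(\mathsf X+i\mathsf Y)\xi|^2\). On \(y=0\) the vector \(\xi\) is imaginary and \(i\D_x\xi\) is real, so \((\xi,i\mathsf X\xi)=\Phi_y|\xi|^2\) there. Integration yields
\begin{equation}\label{eq:bochner}
 \int\bigl(\Delta\Phi-C_N|\nabla u|^2\bigr)|\xi|^2
 \le\int e^{2\Phi}|\vartheta f+i\vartheta's|^2-\int_\T\Phi_y\,e^{2\Phi}|u_y|^2 .
\end{equation}

We choose \(\Phi\) to cancel the curvature term. Let \(\tilde e\) be the even extension of \(|\nabla u|^2\) across \(y=0\), and set
\[
 k_h(z)=\frac1{2\pi}\beta\Bigl(\frac{3|z|}h\Bigr)\log\frac h{|z|},\qquad
 \Phi_0=-C_N\,k_h*\tilde e .
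\]
The kernel is nonnegative, radially nonincreasing and supported in \(\overline B_h\). Moreover \(-\Delta k_h\) differs from the Dirac mass by a function bounded by \(Ch^{-2}\). Since \(\tilde e\) is Lipschitz and even, \(\Phi_0\) is \(C^2\) and
\[
 \Phi_0\le0,\qquad \partial_y\Phi_0(x,0)=0,\qquad
 \Delta\Phi_0\ge C_N|\nabla u|^2-C_1h^{-2}.
\]
At a point \(z\in G_h\), the reflected half of \(\tilde e\) contributes no more than the original half. The kernel is bounded off \(B_{h/4}\), and \(\|k_h\|_2\le Ch\). Thus \eqref{eq:regular-point} gives
\begin{equation}\label{eq:potential-lower}
 -\Phi_0(z)\le C\Lambda+Ch\|\nabla u\|_{L^4(B_{h/4}(z))}^2\le C\qquad(z\in G_h).
\end{equation}

For \(\mu\ge C_1+1\) take
\[
 \Phi=\Phi_0+\tfrac12\log w+\mu(5-y/h)^2 .
\]
Since \((\log w)''\ge-2h^{-2}\), we have \(\Delta\Phi-C_N|\nabla u|^2\ge\mu h^{-2}\). Also \(\Phi_y=-10\mu/h\) on \(y=0\). The factor \((5-y/h)^2\) is at least \(4\) on \(\Sigma_{3h}\) and at most \(1\) on the support of \(\vartheta'\). So \eqref{eq:bochner} and \eqref{eq:s} imply
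\[
 \mu e^{8\mu}\int_{\Sigma_{3h}}we^{2\Phi_0}|s|^2
 \le Ce^{2\mu}\int_{\{4h<y<5h\}}w|s|^2
 +Ce^{50\mu}\Bigl(h^2q^2\max w+\mu h\int_\T w|u_y|^2\Bigr).
\]
Use \eqref{eq:potential-lower} on the left and take \(\mu\) large.
\end{proof}

\begin{corollary}\label{cor:layers}
Assume \((\mathrm H_d)\). If \(d\le r\) and \(rq\le1/10\), then
\begin{equation}\label{eq:layers}
 \int_{G_d\cup\{d\le y<r\}}\bigl(|s|^2+|\nabla u|^2\bigr)\le Crq .
\end{equation}
\end{corollary}

\begin{proof}
For \(d\le h\le1/5\), condition \((\mathrm H_d)\) gives \(\{h\le y<3h\}\subset G_h\). Put \(J(h)=h^{-1}\int_{G_h}|s|^2\). If \(hq>1/10\), the energy bound gives \(J(h)\le Cq\). If \(hq\le1/10\), then \(h\le1/10\) and \(\{4h<y<5h\}\subset G_{2h}\). Lemma~\ref{lem:carleman} with \(w=1\) and \(\eta=1/4\), together with \eqref{eq:q}, then gives \(J(h)\le\frac12J(2h)+Cq\). Iteration shows that \(J(h)\le Cq\) in all cases. Sum \(hJ(h)\) over \(h=2^kd\le r\), \(k\ge0\), and use \eqref{eq:s} to pass from \(s\) to \(\nabla u\).
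\end{proof}

\subsection{Separating the tails of the bubbles}

Assume \((\mathrm H_d)\) with \(d\le1/40\). We remove the bubbles with the cutoff
\[
 \zeta=1-\bigl(1-\beta(1+4m_d/\eps_0)\bigr)\beta(y/d),
\]
and we put
\[
 Z=\{0<\zeta<1\}\cap\{y>0\},\qquad \mathcal N=\int_Z|s|^2 .
\]
One has \(\zeta=1\) wherever \(m_d\le\eps_0/4\) or \(y\ge3d\). If \(y<d\) and \(\zeta(x,y)>0\), then \(m_d(x)<\eps_0/2\). The energy in \(B_{d/2}(x,y)\) is then less than \(\eps_0\), because \(\sech(1/2)>1/2\). With \((\mathrm H_d)\) and \eqref{eq:weight} this gives
\begin{equation}\label{eq:zeta}
 Z\subset\{\zeta>0\}\cap\Sigma_{3d}\subset G_d,\qquad
 |Z|\le Cd^2,\qquad |\nabla\zeta|\le Cd^{-1}\boldsymbol1_Z\ \text{ a.e.}
\end{equation}

\begin{lemma}\label{lem:tail}
For \(d\le h\le1/20\),
\begin{equation}\label{eq:tail}
 \int_{\Sigma_{5h}\cap\{\zeta=1\}}m_h|\nabla u|^2
 \le C\Bigl(\frac hd\Bigr)^{2/3}\mathcal N+Ch^2q^2\log\frac1h .
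\end{equation}
\end{lemma}

\begin{proof}
We first show that for \(z_0=(x_0,0)\) and \(d\le\rho\le1/2\),
\begin{equation}\label{eq:tail-disc}
 \int_{B_\rho(z_0)\cap\{\zeta=1\}}|\nabla u|^2
 \le C\Bigl(\frac\rho d\Bigr)^{2/3}\mathcal N+C\rho^2q^2\log\frac1\rho .
\end{equation}
Put \(r=c_0/q\). By \eqref{eq:layers} and \eqref{eq:zeta}, we can fix \(c_0\le1/20\) so that the energy in \(\{\zeta>0\}\cap\Sigma_{2r}\) is at most \(\eps_0\) whenever \(d\le r\). If \(\rho>r\), then \(\Lambda\le C\rho^2q^2\) and \eqref{eq:tail-disc} holds. So let \(d\le\rho\le r\). Another use of \eqref{eq:layers} gives \(\mathcal N\le Cdq\).

Choose a cutoff \(\omega\) equal to one on \(B_r(z_0)\), supported in \(B_{2r}(z_0)\), with \(|\nabla\omega|\le2/r\). For \(\psi=\zeta\omega\), H\"older's inequality and \eqref{eq:zeta} give
\[
 \bigl\||\nabla\psi|\,s\bigr\|_{4/3}
 \le Cd^{-1}|Z|^{1/4}\mathcal N^{1/2}+Cr^{-1/2}\le Cq^{1/2}.
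\]
By \eqref{eq:L4} and \eqref{eq:s}, both \(\|\psi s\|_4\) and \(\|\psi\nabla u\|_4\) are at most \(Cq^{1/2}\). Now apply \eqref{eq:cauchy} with \(\psi^2\). It gives \(\psi^2|s|\le\mathcal Ig_1+\mathcal Ig_2\), where \(g_1\) and \(g_2\) are the restrictions to \(B_{2r}(z_0)\) of
\[
 Cd^{-1}|s|\boldsymbol1_Z\qquad\text{and}\qquad
 C\bigl(r^{-1}|s|+|f|+\psi^2|\nabla u||s|\bigr).
\]
The first source satisfies \(\|g_1\|_{6/5}\le Cd^{-1/3}\mathcal N^{1/2}\). Hence
\[
 \int_{B_\rho(z_0)}(\mathcal Ig_1)^2\le C\rho^{2/3}\|\mathcal Ig_1\|_3^2
 \le C(\rho/d)^{2/3}\mathcal N .
\]
The second satisfies \(\|g_2\|_2\le Cq\). Split the kernel of \(\mathcal I\) at distance \(\rho\). By Young's inequality the near part of \(\mathcal Ig_2\) has \(L^2\) norm at most \(C\rho q\). The far part involves only distances between \(\rho\) and \(3r<1\), so the Cauchy--Schwarz inequality bounds it on \(B_\rho(z_0)\) by \(Cq(\log(1/\rho))^{1/2}\). Since \(\psi=1\) on \(B_\rho(z_0)\cap\{\zeta=1\}\), this proves \eqref{eq:tail-disc}.

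Finally take equally spaced points \(x_k\in\T\) with spacing between \(h\) and \(2h\). The discs \(B_{6h}(x_k,0)\) cover \(\Sigma_{5h}\). By \eqref{eq:weight},
\[
 \sum_k\ \sup_{|x-x_k|\le6h}m_h(x)\le\frac Ch\int_\T m_h\le C .
\]
Summing \eqref{eq:tail-disc} with \(\rho=6h\) gives \eqref{eq:tail}.
\end{proof}

\subsection{Closing the estimate}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
We claim that
\begin{equation}\label{eq:N}
 \mathcal N\le Cd\int_\T m_d|u_y|^2+Cd^2q^2\log\frac1d .
\end{equation}
If \(dq>1/10\), this follows from the energy bound. If \(m_d\equiv0\), then \(Z\) is empty. Otherwise Lemma~\ref{lem:carleman} applies with \(h=d\) and \(w=m_d\). On \(Z\subset G_d\) we have \(m_d>\eps_0/4\), and on \(\{4d<y<5d\}\) we have \(\zeta=1\). Lemma~\ref{lem:tail} with \(h=d\) and \eqref{eq:s} therefore give
\[
 \frac{\eps_0}4\mathcal N\le C\eta\Bigl(\mathcal N+d^2q^2\log\frac1d\Bigr)
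 +C_\eta\Bigl(d\int_\T m_d|u_y|^2+d^2q^2\Bigr),
\]
with \(C\) independent of \(\eta\). A small \(\eta\) proves \eqref{eq:N}.

Since \(m_d\le m_\ell\) and \(2\ell\ge3d\), we have \(\zeta=1\) on \(\Gamma_\ell\). Insert \eqref{eq:N} into \eqref{eq:tail} with \(h=\ell\). The identity \((\ell/d)^{2/3}d=\ell(d/\ell)^{1/3}\) and the bound \((\ell/d)^{2/3}d^2\le\ell^2\) give \eqref{eq:slope}.
\end{proof}

\section{\bf The height moment and boundary regularity}

\subsection{A differential inequality}

We return to the flow, so that \(m_\ell\), \(\Gamma_\ell\) and \(q\) depend on \(t\). For fixed \(\ell\le1/20\) put
\[
 \chi=1-\bigl(1-4m_\ell/\eps_0\bigr)_+^2,\qquad \psi=\chi\,\beta(y/\ell),\qquad
 Y_\ell(t)=\frac12\int\sigma^2y\,\psi\,|\nabla u|^2 .
\]
The \(C^1\) cutoff \(\psi\) follows the bubbles as they move along the boundary. The factor \(\sigma^2\) cancels the conformal factor in \eqref{eq:energy-identity}.

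\begin{proposition}\label{prop:moment}
There is \(K\ge4\) with the following property. If \(\ell=Kd\le1/20\) and \(u(t)\) satisfies \((\mathrm H_d)\), then
\begin{equation}\label{eq:moment}
 Y_\ell'(t)\ge\frac14\int_\T\chi|u_y|^2-Cd\,q(t)^2\log\frac1d .
\end{equation}
\end{proposition}

\begin{proof}
Until \(K\) is chosen, all constants are independent of it. Write
\[
 \mathcal M=\frac1\ell\int_{\Gamma_\ell}m_\ell|\nabla u|^2 .
\]
By \eqref{eq:weight} and the definition of \(\Gamma_\ell\),
\begin{equation}\label{eq:psi}
 c\,m_\ell\le\chi\le Cm_\ell,\qquad
 |\nabla\psi|\le C\ell^{-1}m_\ell\boldsymbol1_{\Gamma_\ell},\qquad
 |\psi_t|\le C|\partial_tm_\ell|\boldsymbol1_{\Gamma_\ell}\quad\text{a.e.}
\end{equation}
For fixed \(x\), the number \(m_\ell(x)\) has the form \(\int_\Sigma\varphi|\nabla u|^2\) with \(0\le\varphi\le C\) and \(|\nabla\varphi|^2\le C\ell^{-2}\varphi\). Thus \eqref{eq:local-variation} gives
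\begin{equation}\label{eq:mt}
 |\partial_tm_\ell|\le Cq^2+C\ell^{-2}m_\ell .
\end{equation}

Apply \eqref{eq:energy-identity} with \(\varphi=\sigma^2y\psi\). Its boundary term vanishes, and we obtain
\begin{align*}
 Y_\ell'={}&-\int\psi\,u_y\cdot\tau
 +\frac12\int\sigma^2y\,\psi_t|\nabla u|^2
 -\int y\,(\nabla\psi\cdot\nabla u)\cdot\tau\\
 &-\int y\psi\bigl(\tau+2\nabla\log\sigma\cdot\nabla u\bigr)\cdot\tau .
\end{align*}
On the support of \(\psi\) we have \(y\le3\ell\). By \eqref{eq:psi} and \eqref{eq:mt}, the second integral is bounded in absolute value by \(C\ell q^2+C\mathcal M\). Young's inequality gives the same bound for the third. The fourth is bounded by \(C\ell q^2\). For the first we use \eqref{eq:flux-identity} and keep its boundary term. Since \(\int_\T\chi|\gamma_x|^2\le C\ell\), the result is
\[
 Y_\ell'\ge\frac12\int_\T\chi|u_y|^2-C\mathcal M-C\ell q^2 .
\]
By Theorem~\ref{thm:slope} and \eqref{eq:psi},
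\[
 \mathcal M\le CK^{-1/3}\int_\T\chi|u_y|^2+C\ell q^2\log\frac1d .
\]
Choose \(K\) so large that the flux absorbs the first term.
\end{proof}

\subsection{Exclusion of boundary singularities}

\begin{theorem}\label{thm:main}
Let \(M\) be a smooth compact surface with boundary, \(N\) a closed Riemannian manifold, \(T<\infty\), and \(\gamma\in C^\infty(\partial M\times[0,T];N)\). A smooth solution of \eqref{eq:flow} on \(M\times[0,T)\) has no singular point on \(\partial M\). It extends smoothly to \(U\times[0,T]\) for some neighborhood \(U\) of \(\partial M\).
\end{theorem}

\begin{proof}
Embed \(N\) isometrically in \(\mathbb R^n\), and suppose that some boundary component contains a singular point. By Lemma~\ref{lem:singular-set} and Fatou's lemma, the limit map \(u(T)\) has finite energy. As \(\eps_0\) depends only on \(N\), we can choose the collar of this component so thin that
\[
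 S\cap\Sigma\subset\{y=0\},\qquad \int_\Sigma|\nabla u(T)|^2<\eps_0/2 .
\]
Define the height of the highest bubble by
\[
 H(t)=\sup\Bigl\{y\in(0,1]:\ \int_{B_{y/2}(x,y)}|\nabla u(t)|^2\ge\eps_0
 \ \text{for some }x\Bigr\},
\]
with \(\sup\varnothing=0\). Condition \((\mathrm H_d)\) holds at time \(t\) for each \(d>H(t)\). Smooth convergence away from \(y=0\) gives \(H(t)\to0\) as \(t\uparrow T\).

Put \(\delta(t)=\int_t^Tq^2\), which tends to zero by \eqref{eq:q}. Let \(0\le\varphi(y)\le1\) vanish near \(y=2\), with \(|\varphi'|\le C/h\). Integration of \eqref{eq:local-variation} gives
\begin{equation}\label{eq:slow}
 \Bigl|\int\varphi|\nabla u(t')|^2-\int\varphi|\nabla u(t)|^2\Bigr|\le C\delta(t)^{1/2}
 \qquad(t\le t'<T,\ t'-t\le h^2).
\end{equation}

We first show that \(H\) is positive at times arbitrarily close to \(T\). Otherwise take \(t\) close to \(T\) and \(h=(T-t)^{1/2}\). There is \(t'\in(t,T)\) with \(hq(t')\le\delta(t)^{1/2}\). As \(H(t')=0\), we may let \(d\to0\) in \eqref{eq:layers} and obtain \(\int_{\Sigma_{3h}}|\nabla u(t')|^2\le C\delta(t)^{1/2}\). Apply \eqref{eq:slow} with \(\varphi=\beta(y/h)\) from \(t'\) to \(T\). It gives \(\mathfrak m(\{y=0\})\le C\delta(t)^{1/2}\), and the right side tends to zero. This is impossible, because singular points are atoms of \(\mathfrak m\).

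Let \(A\ge2\) be a constant to be fixed below. For large \(j\) put
\[
 d_j=A^{-j},\qquad \ell_j=Kd_j,\qquad t_j=\sup\{t<T:\ H(t)\ge d_j\}.
\]
The times \(t_j<T\) are nondecreasing and tend to \(T\). Condition \((\mathrm H_{d_j})\) holds throughout \((t_j,T)\). By continuity and compactness there is \(z_j=(x_j,y_j)\) with
\begin{equation}\label{eq:top-bubble}
 d_j\le y_j\le H(t_j),\qquad \int_{B_{y_j/2}(z_j)}|\nabla u(t_j)|^2\ge\eps_0 .
\end{equation}

Next we show that the layers above height \(2d_j\) carry little energy at time \(t_j\). More precisely, for fixed \(B>1\) and any sequence \(h_j\to0\) with \(h_j\ge2d_j\),
\begin{equation}\label{eq:empty-layer}
 \int_{\{h_j<y<Bh_j\}}|\nabla u(t_j)|^2\longrightarrow0 .
\end{equation}
Take \(\varphi(y)\) equal to one on \([h_j,Bh_j]\), supported in \([h_j/2,2Bh_j]\), with \(|\varphi'|\le4/h_j\). If \(t_j+h_j^2<T\), choose \(t'\in(t_j,t_j+h_j^2)\) with \(h_jq(t')\le\delta(t_j)^{1/2}\). For large \(j\), estimate \eqref{eq:layers} with \(d=d_j\) and \(r=2Bh_j\) gives \(\int\varphi|\nabla u(t')|^2\le CB\delta(t_j)^{1/2}\). If \(t_j+h_j^2\ge T\), let \(t'\uparrow T\). The same integral then tends to a limit that is at most \(\int_{\Sigma_{2Bh_j}}|\nabla u(T)|^2\). Both bounds tend to zero as \(j\to\infty\), and \eqref{eq:slow} proves \eqref{eq:empty-layer}.

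It follows that \(y_j<4d_j\) for large \(j\). Otherwise \eqref{eq:empty-layer}, with \(h_j=y_j/2\) and \(B=3\) along a subsequence, would contradict \eqref{eq:top-bubble}. So the disc in \eqref{eq:top-bubble} lies in \(\{d_j/2<y<2\ell_j\}\) and has diameter less than \(\ell_j\). On this disc \(m_{\ell_j}\ge\eps_0\sech1>\eps_0/4\), and hence \(\psi=1\). Therefore
\[
 Y_{\ell_j}(t_j)\ge2c_1d_j,\qquad c_1=\tfrac18\eps_0\min_\Sigma\sigma^2 .
\]
At time \(t_{j+1}\), split the moment at height \(2d_{j+1}\). Estimate \eqref{eq:empty-layer} with \(h_{j+1}=2d_{j+1}\) and \(B=3AK/2\) gives
\[
 Y_{\ell_j}(t_{j+1})\le Cd_{j+1}
 +C\ell_j\int_{\{2d_{j+1}<y<3\ell_j\}}|\nabla u(t_{j+1})|^2
 =\Bigl(\frac CA+o(1)\Bigr)d_j .
\]
Here \(C\) does not depend on \(A\). Fix \(A\) with \(C/A\le c_1/2\). For all large \(j\), Proposition~\ref{prop:moment} on \((t_j,t_{j+1})\) now yields
\[
 c_1d_j\le Y_{\ell_j}(t_j)-Y_{\ell_j}(t_{j+1})
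 \le Cd_j\,j\log A\int_{t_j}^{t_{j+1}}q^2\dd t .
\]
Thus \(\int_{t_j}^{t_{j+1}}q^2\dd t\ge c/j\) for all large \(j\). The intervals are disjoint and the harmonic series diverges, which contradicts \eqref{eq:q}. Hence \(S\cap\partial M=\varnothing\), and Lemma~\ref{lem:singular-set} gives the smooth extension.
\end{proof}

Suppose now that \(\gamma\) is smooth and independent of time, and that \(u_0\in H^1(M;N)\) has trace \(\gamma\). The construction of \cite{Struwe,Chang} gives a global weak solution that is smooth on \(M\times(0,\infty)\) outside finitely many points \((P_k,T_k)\). At each of them energy concentrates as \(t\uparrow T_k\).

\begin{corollary}\label{cor:global}
Every \(P_k\) is an interior point of \(M\). The Struwe--Chang solution is smooth in a neighborhood of \(\partial M\times(0,\infty)\).
\end{corollary}

\begin{proof}
The solution is smooth on \(M\times[T_k-\eps,T_k)\) for small \(\eps>0\). Apply Theorem~\ref{thm:main} on this time interval.
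\end{proof}

\begin{remark}
The finiteness of \(T\) enters through the square integrability of \(q=1+\|\tau\|_2\). The constant term accounts for the boundary data, the conformal factor and the map away from the bubbles. The argument therefore does not decide whether a bubble can approach \(\partial M\) as \(t\to\infty\).
\end{remark}

\section*{Declaration on the use of artificial intelligence}
This manuscript, including its proofs, was produced by an artificial intelligence system. It has not been refereed.

\end{document}
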